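\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^\imath}
\newcommand{\Uidot}{\dot{\mathbf U}^\imath}
\newcommand{\one}{\mathbf 1}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\sK}{\mathsf K}
\newcommand{\sT}{\mathsf T}
\newcommand{\sV}{\mathsf V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
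\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\la}{\lambda}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\For}{\operatorname{For}}

\begin{document}

\title[Quantum symmetric pairs at roots of unity]{Quantum symmetric pairs at roots of unity\\ and Kazhdan--Lusztig cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a Kazhdan--Lusztig theory for $\imath$quantum groups at roots of unity of large order, even or odd, for all quantum symmetric pairs of finite type and equal rank. The modules which occur in finite-dimensional representations of the ambient quantum group form a quotient of an affine parabolic category $\cO$. The simple ones are classified by a single right cell of an affine Weyl group. We express the simple modules and the tilting modules through Kazhdan--Lusztig polynomials. Along the way we prove that the universal K-matrix generates all intertwiners between tilting modules.
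\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\U$ be the quantum group of a complex semisimple Lie algebra $\g$, and let $\zeta$ be a root of unity of order $\ell$. The finite-dimensional modules over the divided power form $\U_\zeta$ are governed by an affine Weyl group. Their simple characters are given by Lusztig's formula, through the work of Kazhdan--Lusztig \cite{KL93} and Kashiwara--Tanisaki (see \cite{KT00}). Their tilting characters were found by Soergel \cite{So98}.

An involution $\theta$ of $\g$ with fixed subalgebra $\kk$ gives a quantum symmetric pair $(\U,\Ui)$ \cite{Le99,Ko14}. Bao and Wang \cite{BW18} constructed an integral form of the modified $\imath$quantum group $\Uidot$, together with its canonical basis, and proved that the intertwiner $\Upsilon$ is integral. Their form can be specialized to an algebra $\Uidot_\zeta$. They list modular representation theory among the areas in which they hope for applications.

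\subsection{The goal}

Let $\cC$ be the category of subquotients of the restrictions to $\Uidot_\zeta$ of finite-dimensional $\U_\zeta$-modules. The goal of this paper is to classify the simple objects of $\cC$ and to compute their dimensions and decomposition numbers.

Since $\Ui$ deforms $U(\kk)$, one might expect the answer to be that for the quantum group of $\kk$. At even order this fails already in rank one. There $\Ui$ is generated by one element, whose eigenvalues are the quantum integers $[n]$. If $4\mid\ell$ then $[n]=[\ell/2-n]$, and the $\imath$divided powers do not separate these eigenvalues. So $\cC$ is not a highest weight category, and most weights of $\kk$ do not label a simple module. We shall see that in general roots of $\g$ outside $\kk$ take part in the linkage, and that Kazhdan--Lusztig cells decide which simple modules exist.

\subsection{What was known?}

For odd $\ell$, quantum Frobenius maps were studied by Bao--Sale \cite{BS21} and Bao--Song \cite{BSo}. Song and Zhang \cite{SZ26} studied representations of the De Concini--Kac form, which is a different algebra.

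In quasi-split type AIII one can use Schur duality with Hecke algebras of type B. Lai, Nakano and Xiang \cite{LNX22} studied when the resulting Schur algebras are quasi-hereditary. Munasinghe and Webster \cite{MW23} indexed their simple modules by a subset of the bipartitions, by comparison with cyclotomic $q$-Schur algebras. The latter are related to affine parabolic category $\cO$ by \cite{RSVV16}. We know of no classification or character formula at even order beyond the reach of such dualities.

\subsection{Main results}

We assume throughout that $\theta$ is inner, that is, $\rk\kk=\rk\g$. For simple $\g$ this excludes exactly the types AI (of rank $\ge2$), AII, EI, EIV and $(\mathfrak{so}_{a+b},\mathfrak{so}_a\oplus\mathfrak{so}_b)$ with $a,b$ odd. All parameters allowed in \cite{BW18} are allowed here. We also assume that $\ell$ exceeds a bound depending only on $(\U,\Ui)$; we do not make this bound explicit. By Galois conjugation we may take $\zeta=e^{2\pi i/\ell}$.

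\subsubsection{}
Let $G$ be the simply connected group of $\g$, with weight lattice $X$, and let $K=G^\theta$. The universal K-matrix of Balagovi\'c and Kolb \cite{BK19} gives an automorphism $\sK_T$ of the restriction to $\Uidot_\zeta$ of each $\U_\zeta$-module $T$.

\begin{mainthm}[Theorem~\ref{thm:full}]\label{TA}
Every $\Uidot_\zeta$-homomorphism between tilting $\U_\zeta$-modules is a linear combination of composites of $\U_\zeta$-homomorphisms and maps $\sK_D\otimes1$, with $D$ tilting.
\end{mainthm}

\subsubsection{}
Write $K$ as the centralizer of an element $t=\exp(2\pi i\varpi)$ of a maximal torus, with $\varpi\in X\otimes\mathbb R$. The roots of $K$ are called compact. Let $W_K$, $w_K$, $\rho_K$ and $X_K^+$ be the Weyl group of $K$, its longest element, the half sum of the positive compact roots and the dominant weights. For generic $q$ each $\mu\in X_K^+$ gives a simple $\Ui$-module $V^\imath(\mu)$, which deforms the simple $K$-module of highest weight $\mu$. Put
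\begin{equation}\label{eq:y}
o=\tfrac\ell2\varpi,\qquad y=o+\rho_K+\sigma .
\end{equation}
The vector $\sigma$ is orthogonal to the compact roots, so it vanishes when $\kk$ is semisimple. In the Hermitian case it records the parameters (Proposition~\ref{prop:central}).

For a root $\alpha$ of $\g$ and $k\in\Z$, call the hyperplane $(x,\alpha)=k\ell/2$ \emph{integral} if the reflection in it moves $y$ by an integer multiple of $\alpha$. These reflections generate an affine Weyl group $\cW$. The walls of the alcove $C$ containing $y$ give its simple reflections, and $W_K$, acting with fixed point $o$, is a standard parabolic subgroup. We write $|g|$ for the length, $P_{g,w}$ for the Kazhdan--Lusztig polynomials \cite{KL79}, ${}^K\cW$ for the shortest representatives of $W_K\backslash\cW$, and $W_\la$ for the stabilizer of $\la$.

Given $\mu\in X_K^+$, write $y+\mu=g\la$ with $\la\in\overline C$. Let $x_\mu$ be the shortest and $w_\mu$ the longest such $g$. Put $\sV(y+\mu)=[V^\imath(\mu)]$, and extend this to $y+X$ by $\sV(ux)=(-1)^{|u|}\sV(x)$ for $u\in W_K$.

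An \emph{$\imath$tilting module} is a direct summand of the restriction of a tilting $\U_\zeta$-module.

\begin{mainthm}[Theorem~\ref{thm:tilting}]\label{TB}
The indecomposable $\imath$tilting modules $T^\imath_\zeta(\mu)$ are indexed by $\mu\in X_K^+$. Each of them deforms to generic $q$, and the class of the deformation is
\[
\sum_{g\in\cW/W_\la}P_{g,w_\mu}(1)\,\sV(g\la).
\]
\end{mainthm}

\subsubsection{}
Let $\widehat\g$ be the affine Kac--Moody algebra with Weyl group $\cW$. Let $\cO$ be the sum, over $\la\in\overline C\cap(y+X)$, of the negative level blocks of singularity $W_\la$ in its parabolic category $\cO$ of type $W_K$. The simple objects $L(\mu)$ of $\cO$ are indexed by $X_K^+$.

\begin{mainthm}[Theorem~\ref{thm:quotient}]\label{TC}
There is an exact functor $\cO\to\cC$ which identifies $\cC$ with a Serre quotient of $\cO$. It restricts to an equivalence between the tilting objects of $\cO$ and the $\imath$tilting modules.
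\end{mainthm}

Our main theorem determines the quotient.

\begin{mainthm}[Theorem~\ref{thm:simple}]\label{TD}
The simple objects $L^\imath_\zeta(\mu)$ of $\cC$ are indexed by those $\mu\in X_K^+$ for which $w_Kx_\mu$ lies in the right Kazhdan--Lusztig cell of $w_K$. In the Grothendieck group of $\cC$,
\[
[L^\imath_\zeta(\mu)]=\sum_{g\in{}^K\cW}(-1)^{|x_\mu|-|g|}\,P_{w_Kg,\,w_Kx_\mu}(1)\,\sV(g\la).
\]
For all other $\mu$ the right-hand side is zero.
\end{mainthm}

Together with Weyl's dimension formula for $K$, this gives the dimension of every simple module. The cell condition is a restriction exactly when a noncompact root is integral (Remark~\ref{rem:cell}). For semisimple $\kk$ this happens only at even $\ell$. For instance, for $(E_8,D_8)$ and $4\mid\ell$, the group $\cW$ has type $\widetilde E_8$ and $W_K$ is its parabolic subgroup of type $D_8$.

Theorems~\ref{TC} and \ref{TD} have a counterpart for finite Weyl groups, in the work of Irving \cite{Ir85} and Stroppel \cite{St03} on projective-injective modules in parabolic category $\cO$.

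\subsection{Strategy of proofs}

The algebra $\Ui$ has no triangular decomposition to work with. We use instead that a K-matrix and the double braiding with a Verma module satisfy the same equation. Both therefore give representations of one category $\cH$, a form of the category of Harish-Chandra bimodules. The steps are as follows.
\begin{enumerate}
\item Identify the completions of $\cH$ with affine Soergel bimodules, using Verma modules.
\item Compute the central characters of the modules $V^\imath(\mu)$.
\item Prove that $\cH$ surjects onto $\Uidot_\zeta$-homomorphisms. This gives Theorems~\ref{TA} and \ref{TB}.
\item Represent the forgetful functor by the cyclic modules $L^\imath(\la,\mu)$ of \cite{BW18}. Deduce that it is exact on $\cO$, and find its kernel.
\end{enumerate}
Step (1) follows Bernstein--Gelfand \cite{BG80} and Soergel \cite{So90}. The use of Sevostyanov's Whittaker functor \cite{Se00} for this purpose is taken from Losev \cite{Lo23}; see also Vu \cite{Vu26}. These two papers assume that $\ell$ is odd. We need all $\ell$ and nonintegral central characters, so we give proofs.

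\subsection{The organization}

Section~\ref{sec:H} introduces $\cH$ and computes it on Verma modules. Section~\ref{sec:Soergel} completes step (1). Section~\ref{sec:generic} treats quantum symmetric pairs at generic $q$. Theorems~\ref{TA} and \ref{TB} are proved in Section~\ref{sec:tilting}, and Theorems~\ref{TC} and \ref{TD} in Section~\ref{sec:simple}.

\section{Cylinder twists and Verma modules}\label{sec:H}

In this section we define the category $\cH$ and show that it computes the homomorphisms between tensor products of a Verma module with tilting modules.

\subsection{Tilting modules}\label{subsec:tilt}

We follow the conventions of \cite{Lu94,BW18} for $\U$, with the simply connected root datum. Thus $\Delta(F_i)=1\otimes F_i+F_i\otimes\widetilde K_{-i}$. Let $W$ be the Weyl group and $E=X\otimes\mathbb R$. The invariant form on $E$ satisfies $q_i^2=q^{(\alpha_i,\alpha_i)}$. We extend it bilinearly to $E_\C$, and put $\|x\|^2=(x,x)$ and $\alpha^\vee=2\alpha/(\alpha,\alpha)$. Let $\bT=\Hom(X,\C^\times)$, and write $z^\nu$ for the value of $z\in\bT$ on $\nu$.

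Put $q^a=e^{a\hbar}$, and let $q^{2x}$ be the point $\nu\mapsto q^{2(x,\nu)}$ of the torus. Set
\[
\hbar_0=2\pi i/\ell,\qquad h=\hbar-\hbar_0,\qquad R=\C[[h]],\qquad F=\C((h)).
\]
Modules over the divided power forms $\U_R$ and $\U_\zeta$ are $X$-graded, of type 1, and free of finite rank. Let $V(\la)$, $H^0(\la)$ and $T(\la)$ be the Weyl, dual Weyl and indecomposable tilting modules. We use the following standard facts over $R$ and over $\C=R/h$; see \cite{An03,Kan98}.
\begin{itemize}
\item $\operatorname{Ext}^{>0}(V(\la),H^0(\mu))=0$, and tensor products preserve good filtrations.
\item Tilting modules and the homomorphisms between them lift from $\C$ to $R$.
\item A module with a Weyl filtration has a finite coresolution by tilting modules.
\item The Steinberg module $\mathrm{St}$ is projective over $\U_\zeta$. Projective $\U_\zeta$-modules are injective and tilting.
\end{itemize}
Tilting modules form a ribbon category. Its braiding $c$ is that of \cite[32.1]{Lu94}, and its twist $\vartheta$ acts on $V(\la)$ by $q^{-(\la,\la+2\rho)}$. Below, $T,T',D,D'$ denote tilting $\U_R$-modules.

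\subsection{The category $\cH$}

Let $N$ be an object of a right module category over the tilting modules, with torsion-free morphism spaces. A \emph{cylinder twist} on $N$ is a family of automorphisms $\sK_D$ of $N\otimes D$, natural in $D$, such that
\begin{equation}\label{eq:cyl}
\sK_{D\otimes D'}=(\sK_D\otimes1)(1\otimes c_{D',D})(\sK_{D'}\otimes1)(1\otimes c_{D,D'}).
\end{equation}
Then $N\otimes T$ carries the cylinder twist $(\sK_T^{-1}\otimes1)\sK_{T\otimes D}$.

Consider the maps
\begin{equation}\label{eq:ann}
(1\otimes f)(\sK_D\otimes1)(1\otimes g):N\otimes T\longrightarrow N\otimes T',
\end{equation}
where $g:T\to D\otimes D'$ and $f:D\otimes D'\to T'$ are $\U_R$-linear. By \eqref{eq:cyl} and naturality, a composite of two such maps has the same form, given by a formula independent of $N$. By rigidity we may take $D'=D^*\otimes T'$ and let $f$ be an evaluation. Over $F$ we may further take $D$ simple. So \eqref{eq:ann} depends only on a class in
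\[
\cH_F(T,T')=\bigoplus_{\la\in X^+}\Hom_{\U_F}\big(T,V(\la)\otimes V(\la)^*\otimes T'\big).
\]
These are the morphism spaces of the category of free modules over the reflection equation algebra; see \cite{BBJ18}. Let $\cH(T,T')$ be the $R$-span of the classes of the expressions \eqref{eq:ann}. This defines a category $\cH$, and every cylinder twist defines a functor $T\mapsto N\otimes T$ on it. It is stable under tensoring with tilting modules on either side, and $\cH(T,T')=\cH(\one,T'\otimes T^*)$.

Put $Z=\cH(\one,\one)$. It acts on $N\otimes T$ in two ways. The \emph{inner} action, through $N$, makes $\cH$ a $Z$-linear category. The \emph{outer} action uses the cylinder twist of $N\otimes T$.

\subsection{Verma modules}\label{subsec:Verma}

Let $\U^-_\circ$ be the $R$-algebra generated by the $F_i$. For large $\ell$ it contains the root vectors, and it is the lattice dual to $\U_R^+$ under Lusztig's form. Let $P=R[\frac12X]$, with basis $z^\nu$. The universal Verma module is $M=P\otimes\U^-_\circ m$, where $\widetilde K_i m=z^{\alpha_i/2}q^{-(\rho,\alpha_i)}m$. It is stable under the $E_i^{(n)}$. The quasi-R-matrix is a sum over dual bases, so the braidings of $M$ with $D$ are defined over $P$. Hence
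\[
\sK_D=c_{D,M}\,c_{M,D}\,(1\otimes\vartheta_D)
\]
is a cylinder twist on $M$.

For $\varphi:M\to M\otimes T$ write $\varphi(m)=m\otimes\langle\varphi\rangle+\cdots$. We call $\langle\varphi\rangle\in P\otimes T_0$ the expectation value; it determines $\varphi$. A homomorphism $\Phi:D\to D\otimes T$ gives an element $[\Phi]\in\cH(\one,T)$, obtained by applying $\sK_{D^*}(1\otimes\vartheta^{-1})$ and $\Phi$ between a coevaluation and an evaluation. Only the Cartan part of the double braiding takes $m$ back to $m$. So
\begin{equation}\label{eq:exp}
\langle[\Phi]\rangle=\sum_\nu u_\nu\,z^\nu\operatorname{tr}_{D_\nu}(\Phi),
\end{equation}
where the $u_\nu$ are powers of $q$. In particular the action on $M$ identifies $Z$ with $R[X]^W$.

Over $\Frac P$, the module $M\otimes T$ is the sum of Verma modules with parameters $zq^{2\nu}$ and multiplicity spaces $T_\nu$. On the component $\nu$, the outer action of $f\in Z$ and the operator $\sK_T$ are the scalars
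\begin{equation}\label{eq:eig}
f(zq^{2\nu})\qquad\text{and}\qquad z^{-\nu}q^{-\|\nu\|^2}.
\end{equation}

Order the simple roots. Let $\beta$ be the bilinear form with $\beta(\alpha_i,\alpha_j)=(\alpha_i,\alpha_j)$ for $i<j$ and $\beta(\alpha_i,\alpha_j)=0$ otherwise. The formula
\[
\chi(F_{i_1}\cdots F_{i_k})=q^{\sum_{a<b}\beta(\alpha_{i_a},\alpha_{i_b})}
\]
defines a linear form on $\U^-_\circ$, since it kills the Serre relations by \cite[1.3.4]{Lu94}. It is multiplicative up to powers of $q$.

For $x\in X$ let $M(x)$ be the Verma module over $F$ with $z=q^{2x}$, that is, with highest weight $x-\rho$. We recall three facts \cite[Ch.~4]{Jo95}. We have $\dim\Hom(M(x'),M(x))\le1$. We have $M(s_\alpha x)\subset M(x)$ if $\alpha>0$ and $(x,\alpha)\ge0$. If $x$ is dominant, then $M(wx)\subset M(x)$ is generated by a monomial in the $F_i$.

\begin{lem}\label{lem:sing}
Let $\alpha>0$ and $n\ge1$. At a generic point of the hypersurface $z^\alpha=q^{n(\alpha,\alpha)}$ over $F$, the Verma module has a nonzero singular vector $um$ with $u$ of weight $-n\alpha$. Every such vector satisfies $\chi(u)\neq0$.
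\end{lem}

\begin{proof}
The equations for $u$ involve only the $z^{\alpha_i}$. In these coordinates the hypersurface is irreducible, and the points $x\in X$ with $(x,\alpha^\vee)=n$ are dense in it. The existence of $u$ is a closed condition, and so is the existence of $u$ with $\chi(u)=0$. So it suffices to consider such points $x$. Both $M(x)$ and $M(s_\alpha x)$ are generated by monomials inside one dominant Verma module. By uniqueness of embeddings, $u$ times the first monomial is a nonzero multiple of the second. Hence $\chi(u)\ne0$.
\end{proof}

\subsection{The action on Verma modules}

The determinant argument below is of Parthasarathy--Ranga Rao--Varadarajan type; compare \cite{Jo95,ES98}.

\begin{prop}\label{prop:PRV}
The $Z$-module $\cH(T,T')$ is free, and
\[
\cH(T,T')\otimes_ZP\;\cong\;\Hom(M\otimes T,M\otimes T').
\]
\end{prop}

\begin{proof}
By adjunction it suffices to treat $\cH(\one,T)$.

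(1) For $\la\in X^+$ let $T_0[\la]$ consist of the $v\in T_0$ with $E_i^{(n)}v=0$ for all $i$ and all $n>(\la,\alpha_i^\vee)$. The highest matrix coefficient identifies $\Hom(V(\la),H^0(\la)\otimes T)$ with $T_0[\la]$. Hence $T\mapsto T_0[\la]$ is exact on modules with a good filtration. For a dual Weyl module, this subspace is spanned by the dual canonical basis elements $b$ of weight $0$ with $\varepsilon_i(b)\le(\la,\alpha_i^\vee)$ for all $i$ \cite[\S5]{Ka93}. By lifting along a good filtration we get a basis $\{v_b\}$ of $T_0$ and dominant weights $\la_b$ with two properties. The $v_b$ with $\la-\la_b\in X^+$ span $T_0[\la]$, and $\Lambda=\sum_b\la_b$ satisfies
\begin{equation}\label{eq:Lambda}
(\Lambda,\alpha_i^\vee)=\sum_{n\ge1}\rk T_{n\alpha_i}.
\end{equation}
The map $V(\la_b)\to H^0(\la_b)\otimes T$ given by $v_b$ lifts to a map $T(\la_b)\to T(\la_b)\otimes T$. By \eqref{eq:exp} we obtain $f_b\in\cH(\one,T)$ whose expectation value has highest term $z^{\la_b}v_b$ and involves only weights of $T(\la_b)$.

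(2) Let $0\ne f\in\cH(\one,T)$, and let $\la$ be maximal among the components of $f$ in $\cH_F$. The coefficient of $z^\la$ in $\langle f\rangle$ is a nonzero element of $T_0[\la]$. We can remove the component $\la$ by subtracting a combination of the elements $\operatorname{ch}T(\la-\la_b)\cdot f_b$, and this changes only lower components. By induction the $f_b$ generate $\cH(\one,T)$ over $Z$.

(3) Put
\[
d=\prod_{\alpha>0}\prod_{n\ge1}\big(z^{\alpha/2}-q^{n(\alpha,\alpha)}z^{-\alpha/2}\big)^{\rk T_{n\alpha}}.
\]
We claim that $d$ divides the determinant of the expectation values of any $\rk T_0$ homomorphisms $M\to M\otimes T$. Since the highest coefficient of $d$ is $1$, we may check this over $F$. Let $\overline M$ be the Verma module at a generic point of the hypersurface $z^\alpha=q^{n(\alpha,\alpha)}$, and let $\overline M'\subset\overline M$ be the Verma submodule from Lemma~\ref{lem:sing}. Among the parameters $zq^{2\nu}$, only these two have the central character of $\overline M$. Hence $\dim\Hom(\overline M,N)$ is the multiplicity of $\overline M$ in a Verma flag of $N$, for $N=\overline M\otimes T$ and for $N=\overline M'\otimes T$. These multiplicities are $\rk T_0$ and $\rk T_{n\alpha}$. Maps into $\overline M'\otimes T$ have expectation value zero. So the expectation values span a subspace of codimension at least $\rk T_{n\alpha}$, and the claim follows.

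(4) By \eqref{eq:Lambda}, the Newton polytope of $d$ is the convex hull of $W\Lambda$. The determinant of the $\langle f_b\rangle$ is supported in this polytope, and its coefficient of $z^\Lambda$ is a unit. So it is a unit multiple of $d$. By (3) and Cramer's rule, the $f_b$ form a $P$-basis of $\Hom(M,M\otimes T)$.
\end{proof}

Step (2) also shows that $\cH_F$ acts faithfully on $M$. The next lemma holds over any field in which $q$ is transcendental. Put $\delta(z)=z^\rho\prod_{\alpha>0}(1-z^{-\alpha})$.

\begin{lem}\label{lem:trace}
\begin{enumerate}
\item The operators $\sK_T$ commute with all morphisms of $\cH$.
\item Suppose $Z$ acts on $N$ through a point $p$ of the torus. Then each joint eigenvalue of the outer action of $Z$ and of $\sK_T$ on $N\otimes T$ is given by \eqref{eq:eig} with $z=p$, for some weight $\nu$ of $T$.
\item Let $f\in\cH(T,T)$ act on the multiplicity space $T_\nu\otimes\Frac P$ by $f_\nu$. The partial quantum trace of $f$ over $T$, an element of $Z$, is
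\[
\operatorname{tr}(f)=\sum_\nu\operatorname{Tr}(f_\nu)\,\frac{\delta(zq^{2\nu})}{\delta(z)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:eig} and faithfulness. The $Z$-algebra generated by the operators in (2) embeds in $\prod_\nu P$, which is integral over it. So each of its characters extends to a factor $P$. Conjugating by $W$ gives (2). It suffices to check (3) on the simple quotient of $M(x)$ for $x\gg0$. There it is the formula for quantum dimensions.
\end{proof}

\section{Affine Soergel bimodules}\label{sec:Soergel}

In this section we decompose the tensor products of a deformed Verma module with tilting modules. No symmetric pair is involved.

\subsection{Linkage}

Let $S=R[[\xi]]$, where $\xi$ is a formal vector in $E_\C$, and let $\mathfrak m$ be its maximal ideal. For $x\in E_\C$ let $M_x$ be obtained from $M$ by the substitution $z=q^{2x}e^{2\xi}$. We grade it so that $m$ has degree $x$. Let $\cM$ be the category of graded $S$-modules, with operators $E_i^{(n)}$ and $F_i$, which become $\U$-modules over $\Frac S$ and have a finite filtration by modules $M_x$. Here $\widetilde K_i$ acts in degree $x$ as it does on $m\in M_x$. Such a filtration exists if and only if the module is graded free of finite rank over $S\otimes\U^-_\circ$. So $\cM$ is closed under direct summands and under $\otimes T$. Its morphism spaces are the intersections of their localizations at the primes of height one.

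Let $W_\ell=W\ltimes\frac\ell2Q^\vee$, where $Q^\vee\subset E$ is the lattice dual to $X$. It is generated by the reflections $s_H$ in the hyperplanes $H:(x,\alpha)=k\ell/2$. An element $g:x\mapsto wx+\gamma$ acts on $\xi$ by $\xi\mapsto w\xi-h\gamma$, and hence on $S$. The fixed locus of $s_H$ is defined by
\[
a_H=(\xi,\alpha)+hk\ell/2 .
\]
Let $c_x:Z\to S$ be the central character of $M_x$. Then $c_{gx}=g\circ c_x$. The map $c_x$ identifies a completion of $Z$ with the ring $S^x$ of invariants of the stabilizer of $x$.

Fix $y\in E_\C$ which lies on no hyperplane. Define the integral hyperplanes, the group $\cW$ and the alcove $C$ as in the introduction. The imaginary part of $y$ is orthogonal to all integral roots, and we ignore it when speaking of alcoves. Every hyperplane through a point of $y+X$ is integral.

\begin{lem}\label{lem:local}
Let $N\in\cM$ have degrees in $y+X$, and let $\mathfrak p\subset S$ be a prime of height one. If $\mathfrak p=(a_H)$ with $H$ integral, then $N_{\mathfrak p}$ is a direct sum of modules each of which is filtered by $M_x$ and $M_{s_Hx}$ for one $x$. Otherwise $N_{\mathfrak p}$ is a direct sum of Verma modules.
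\end{lem}

\begin{proof}
We may assume that the degrees are congruent modulo the root lattice. Let $h\notin\mathfrak p$. If $c_x\equiv c_{x'}$ modulo $\mathfrak p$, then $x'=gx$ for some $g\in W_\ell$ which fixes the divisor $\mathfrak p$ pointwise. So $g=1$, or $g=s_H$ and $\mathfrak p=(a_H)$. In the second case $H$ is integral. Now decompose by central characters.

Let $\mathfrak p=(h)$. Pair $e\in\U^+_R$ with $n\in M_x$ by taking the coefficient of $m$ in $en$. In each weight, the determinant is a Laurent polynomial in $z$. Its extreme coefficient is, up to a unit, the determinant of Lusztig's form on $\U^+_R\times\U^-_\circ$, which is a unit. So the pairing is perfect over $S_{\mathfrak p}$. In an extension of $M_{x'}$ by $M_x$, we can therefore choose a lift $v$ of the generator for which $\U^+_Rv$ has no component along $m$. Since $M_x$ is generically simple, $v$ is singular. So the extension splits.
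\end{proof}

It follows that the projections onto $\cW$-orbits have no poles. Thus $N=\bigoplus_\la\pr_\la N$, where $\la\in\overline C\cap(y+X)$ and $\pr_\la N$ lies in the subcategory $\cM_\la$ of modules filtered by the $M_{g\la}$ with $g\in\cW$. The action of $Z$ on $\cM_\la$ extends to an action of $S^\la$, which we write on the right.

\subsection{The Whittaker functor}

Let $F_i'$ act in degree $x$ as $q^{\beta(\alpha_i,x)}F_i$, and put
\[
\bV(N)=N\Big/\sum_i(F_i'-1)N .
\]
Then $\bV(M_x)=S$, and the image of $um$ is $\chi(u)$ times a power of $q$. By freeness, $\bV$ is exact on $\cM$. It sends $\cM_\la$ to $(S,S^\la)$-bimodules.

\begin{prop}\label{prop:ff}
The functor $\bV$ is fully faithful on $\cM_\la$.
\end{prop}

\begin{proof}
This is clear over $\Frac S$, where the Verma modules are separated by $Z$. Let $f:N\to N'$ be defined over $\Frac S$, with $\bV(f)$ regular, and suppose that $f$ has a pole along $\mathfrak p$. By Lemma~\ref{lem:local} we have $\mathfrak p=(a_H)$, and we may assume that $N$ and $N'$ involve only $M_x$ and $M_{x'}$ with $x'=s_Hx<x$. Clearing the pole and reducing modulo $\mathfrak p$ gives $\bar f\ne0$ with $\bV(\bar f)=0$.

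Each of the two reduced modules has a submodule which is a sum of copies of $\overline M_x$, with quotient a sum of copies of $\overline M_{x'}$. The maps induced by $\bar f$ on these pieces are scalar matrices, so they vanish. Thus $\bar f$ gives a nonzero map $\overline M_{x'}\to\overline M_x$ killed by $\bV$. This contradicts Lemma~\ref{lem:sing}.
\end{proof}

Let $T=T(\nu)$, and let $\eta$ and $\eta'$ generate its highest and lowest weight spaces. The projection of $T$ onto $R\eta$ and the inclusion of $R\eta'$ commute with the $F_i$. After rescaling the homogeneous components of $N$ by powers of $q$, they induce natural maps
\[
a:\bV(N\otimes T)\to\bV(N),\qquad b:\bV(N)\to\bV(N\otimes T).
\]

\begin{lem}\label{lem:corner}
Let $\nu'\in W\nu$, and let $\pi$ be the projection of $M_x\otimes T$ onto its component $M_{x+\nu'}$ over $\Frac S$. Up to a unit of $S$,
\begin{equation}\label{eq:corner}
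a\,\bV(\pi)\,b=\prod_{\alpha:\,(\nu',\alpha)>0}\ \prod_{0\le j<(\nu',\alpha^\vee)}\big(z^\alpha q^{j(\alpha,\alpha)}-1\big)^{-1},\qquad z=q^{2x}e^{2\xi}.
\end{equation}
\end{lem}

\begin{proof}
Let $um$ be the $\eta$-component of $\pi(m\otimes\eta')$. The left side is $\chi(u)$ times a power of $q$, and $\chi(u)$ is a rational function of $z$. So we may compute over $F$, on a dense set of points $x\in X$, with $V(\nu)$ in place of $T$. We ignore units of $R$ and powers of $q$ whose exponents are affine functions of $x$.

First let $x\gg0$. Apply to $m\otimes\eta$ the monomial which generates $M(w_0(x+\nu))$ in $M(x+\nu)$. Its factors have the form $F_i^{r+s}$, where $r=(x,\alpha^\vee)$, $s=(\nu,\alpha^\vee)$ and $\alpha$ runs through the positive roots. The resulting singular vector lies in $M(w_0x)\otimes V(\nu)$; see \cite[\S3]{EV02}. By the binomial formula for $\Delta(F_i^{r+s})$, each factor applies $F_i^{(s)}$ to the expectation value, which is an extremal vector, and multiplies it by $[r+s]_\alpha^!/[r]_\alpha^!$. The $\eta$-component of the singular vector is a monomial applied to the generator of $M(x)$. So the singular vector in $M(w_0x)\otimes V(\nu)$ with expectation value $\eta'$ has an $\eta$-component on which $\chi$ takes the value
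\begin{equation}\label{eq:dyn}
\prod_{\alpha>0}[r]^!_\alpha\big/[r+s]^!_\alpha .
\end{equation}

Now let $\nu'=\nu$. Then $\pi$ is a map $M(x)\otimes V(\nu)\to M(x+\nu)$ followed by the inclusion with generator $m\otimes\eta$. The first map is adjoint to the singular vector in $M(x+\nu)\otimes V(\nu)^*$ whose expectation value is the lowest weight vector. Its value on $m\otimes\eta'$ is the highest component of that singular vector. Apply \eqref{eq:dyn} to $V(\nu)^*$, with $x+\nu$ in place of $w_0x$. This gives \eqref{eq:corner} for $x\ll0$, and so for all $x$.

Finally, for $x\gg0$ the inclusion $M(wx)\subset M(x)$ is generated by a monomial, so it induces an isomorphism under $\bV$. It is compatible with $a$ and $b$, and it matches the projections for $w\nu$ and $\nu$. This gives \eqref{eq:corner} for $\nu'=w\nu$.
\end{proof}

The factor $z^\alpha q^{j(\alpha,\alpha)}-1$ is a unit unless $x+j\alpha/2$ lies on a hyperplane $H$ orthogonal to $\alpha$. In that case it is a unit multiple of $a_H$, and $H$ is integral if $x\in y+X$.

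\subsection{Translation functors}

Let $\la\in\overline C\cap(y+X)$, and let $\nu$ be the dominant conjugate of $\la-y$. We have biadjoint exact functors
\[
\sT_y^\la=\pr_\la(-\otimes T(\nu)):\cM_y\to\cM_\la,\qquad \sT_\la^y=\pr_y(-\otimes T(\nu)^*):\cM_\la\to\cM_y .
\]
For $g\in\cW$ we have $\|y-g\la\|\ge\|y-\la\|$, with equality only if $g\la=\la$. As usual it follows that $\sT_y^\la M_{gy}=M_{g\la}$, and that $\sT_\la^yM_{g\la}$ is filtered by the $M_{guy}$ with $u\in W_\la$, each occurring once.

\begin{prop}\label{prop:transl}
There are natural isomorphisms
\[
\bV(\sT_y^\la N)\cong\bV(N)|_{S^\la},\qquad \bV(\sT_\la^yN)\cong\bV(N)\otimes_{S^\la}S .
\]
In particular $\sT_y^\la\sT_\la^y$ is a direct sum of $|W_\la|$ copies of the identity.
\end{prop}

\begin{proof}
On both translated modules, the inner and outer actions of $S^\la$ agree, as one sees over $\Frac S$. So we have natural bimodule maps
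\[
a:\bV(\sT_y^\la N)\to\bV(N),\qquad \bV(N)\otimes_{S^\la}S\to\bV(\sT^y_\la N),\quad v\otimes f\mapsto(\pr_y b(v))f .
\]
By exactness it suffices to show that they are bijective on Verma modules.

For $N=M_{gy}$, no integral hyperplane contains $gy$ or strictly separates it from $g\la$. So \eqref{eq:corner} is a unit, and the first map is bijective.

Let $N=M_{g\la}$. For the component $M_{guy}$, the value $\gamma_u$ of \eqref{eq:corner} is a unit times $\prod_{H\ni g\la}a_H^{-1}$. Choose a basis $\{f_i\}$ of $S$ over $S^\la$. The matrix with entries
\[
a\big((\pr_yb(1))f_if_j\big)=\sum_{u\in W_\la}\gamma_u\,(guf_i)(guf_j)
\]
has determinant $\prod_u\gamma_u\cdot\det(guf_i)^2$. By the invariant theory of finite reflection groups, $\det(guf_i)$ is a unit times $\prod_{H\ni g\la}a_H^{|W_\la|/2}$. So the determinant is a unit. Hence the second map is a split injection between free modules of equal rank.
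\end{proof}

Each wall $s$ of $C$ contains a coset of the lattice $X\cap\alpha^\perp$ inside $y+X$, and the corresponding facet contains a ball of radius proportional to $\ell$. So for large $\ell$ there is $\la_s\in\overline C\cap(y+X)$ with stabilizer $\{1,s\}$. Put $\Theta_s=\sT_{\la_s}^y\sT_y^{\la_s}$. Composites of the $\Theta_s$ are called Bott--Samelson functors.

\begin{prop}\label{prop:BS}
Let $T$ be trivial or a fundamental tilting module, and let $\la,\mu\in\overline C\cap(y+X)$. Then
\[
\Psi=\sT_\mu^y\circ\pr_\mu(-\otimes T)\circ\sT_y^\la
\]
is a direct summand of a direct sum of Bott--Samelson functors.
\end{prop}

\begin{proof}
We start with a remark. By Proposition~\ref{prop:PRV} and the formula $c_{gy}=g\circ c_y$, the spaces $\Hom(M_{gy}\otimes D,M_{gy}\otimes D')$, for $g\in W_\ell$, are all identified with $\cH(D,D')\otimes_ZS$. Let $D$ be a tensor product. Over $\Frac S$, the module $M_y\otimes D$ decomposes according to the paths $(y,\,y+\nu_1,\,y+\nu_1+\nu_2,\dots)$. The projections are spectral projections for outer actions of $Z$. So our identification takes each path to its image under $g$.

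Now $\Psi$ and the Bott--Samelson functors are cut out by $\cW$-stable sets of paths. Moreover $\cH(D,D')\otimes_ZS$ acts naturally on $N\otimes D$ for all $N\in\cM_y$. Hence a morphism between the values of two such functors on $M_y$ extends to a natural transformation, compatibly with composition. So it suffices to show that $\Psi M_y$ is a summand of a sum of Bott--Samelson objects. By the same remark, in doing so we may conjugate all the data by an element of $W$.

Assume $\Psi\ne0$, and let $r$ bound the lengths of the weights of $T$. Let $J$ be the set of walls of $C$ within distance $r$ of $\la$. For large $\ell$ they have a common point, so they generate a finite group $W_J$. Let $\nu$ be a weight of $T$. We can move $\la+\nu$ into $\overline C$ by reflecting successively in separating walls. This never increases the distance to $\la$, so only walls in $J$ are used. It follows that $W_\la,W_\mu\subset W_J$. It also follows that $\Psi$ and its adjoint preserve the category $\cM^J$ of modules filtered by the $M_{gy}$ with $g\in W_J$.

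The inward normal roots of the walls in $J$ are linearly independent. After conjugating by $W$ we may assume that they are positive. Then $y$ is the highest degree occurring in $\cM^J$, so $M_y$ is projective in this exact category. By adjunction, so are $\Psi M_y$ and the Bott--Samelson objects for $J$. For a reduced word $g=s_1\cdots s_k$, the module $M_{gy}$ is the lowest Verma subquotient of $\Theta_{s_k}\cdots\Theta_{s_1}M_y$, and so it is a quotient. By the horseshoe lemma, $\Psi M_y$ is a quotient of a sum of Bott--Samelson objects, with kernel in $\cM^J$. This surjection splits.
\end{proof}

Every tilting module is a summand of a sum of tensor products of fundamental ones. Propositions~\ref{prop:transl} and \ref{prop:BS} therefore give the following statement.
\begin{equation}\label{eq:elem}
\begin{gathered}
\text{Each functor $\pr_\mu(-\otimes T)$ on $\cM_\la$ is a summand of a sum}\\
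\text{of functors $\sT_y^\mu\,\Theta_{s_k}\cdots\Theta_{s_1}\sT_\la^y$.}
\end{gathered}
\end{equation}

\subsection{The indecomposable summands}\label{subsec:indec}

Let $\cP=\bigoplus_\la\cP_\la$ be the category of direct summands of the modules $M_y\otimes T$.

\begin{thm}\label{thm:P}
The indecomposable objects $Y(x)$ of $\cP$ are indexed by $x\in y+X$. If $x=w\la$, with $\la\in\overline C$ and $w$ longest in $wW_\la$, then $M_{g\la}$ has multiplicity $P_{g,w}(1)$ in $Y(x)$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:ff} and \ref{prop:transl} and by \eqref{eq:elem}, the functor $\bV$ identifies $\cP_y$ with the category of summands of sums of the bimodules $S\otimes_{S^{s_1}}\cdots\otimes_{S^{s_k}}S$. These are completions of Bott--Samelson bimodules for a faithful realization of $\cW$ in characteristic zero.

Morphism spaces between Bott--Samelson bimodules have double leaves bases \cite{EW16,Ab21}. So they commute with base change along a map of realizations. The realization freely spanned by the simple roots maps both to ours and to the Kac--Moody realization. Hence Soergel's conjecture \cite{EW14} holds for ours. The indecomposable bimodule $B_w$ has generic ranks $P_{g,w}(1)$. Its endomorphism ring is nonnegatively graded with degree zero part $\C$, so $B_w$ stays indecomposable after completion. This proves the theorem for $\la=y$.

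Let $Y\in\cP_\la$ be indecomposable. Then $\End(\sT_\la^yY)=\End(Y)\otimes_{S^\la}S$ is local, so $\sT_\la^yY$ corresponds to some $B_w$. The multiplicity of $M_{gy}$ in it equals that of $M_{g\la}$ in $Y$. So $w$ is longest in its coset, and $Y$ has the stated multiplicities. Applying $\sT_y^\la$ shows that $w$ determines $Y$. Conversely, if $w$ is longest in its coset, the summand of $\sT_y^\la B_w$ which involves $M_{w\la}$ corresponds to $w$.
\end{proof}

\section{Quantum symmetric pairs at generic $q$}\label{sec:generic}

In this section we compute the action of $Z$ on simple $\Ui$-modules. This determines the point $y$.

\subsection{The K-matrix}\label{subsec:K}

Let $\Ui$ be the $\imath$quantum group of a Satake diagram $(\mathbb I_\bullet,\tau)$. Its parameters are as in \cite[Definition~3.5]{BW18}, with the standing assumption of that paper that $\varsigma_i=q_i^{-1}$ if $\kappa_i\ne0$. On $X$ we have $\theta=-w_\bullet\tau$. Put $\breve X=(1-\theta)X$ and $X_\imath=X/\breve X$. Our assumption that $\theta$ is inner means that $\tau=-w_0$.

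The integral form of $\Uidot$ consists of the elements which preserve the integral form of $\dot\U$ \cite[Definition~3.19]{BW18}. It gives algebras $\Uidot_R$ and $\Uidot_\zeta$. If $u$ is integral and we expand $\Delta(u)$ along the canonical basis in the second factor, then the coefficients are integral by this definition. So modules over these algebras form right module categories over $\U_R$-modules and $\U_\zeta$-modules. For the same reason, the anti-involution $\wp$ of \cite[Proposition~4.6]{BW18} preserves the integral form.

Since $\tau=-w_0$, the universal K-matrix of \cite[Corollary~7.7, Theorem~9.5]{BK19} commutes with $\Ui$ and satisfies \eqref{eq:cyl}. It has the form
\[
\sK=\Upsilon\,\widetilde g\;\mathtt T_{w_\bullet}^{-1}\mathtt T_{w_0}^{-1},
\]
where $\widetilde g$ is diagonal, with entries that are roots of unity times rational powers of $q$. It preserves the $X_\imath$-grading. The intertwiner $\Upsilon$ is integral by \cite[Theorem~5.3]{BW18}. So $\sK$ is a cylinder twist on the trivial $\Uidot_R$-module $\one$.

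At $q=1$ the algebra $\Ui$ becomes $U(\kk)$ \cite[\S10]{Ko14}. There $\Upsilon$ commutes with $\kk$ and fixes highest weight vectors. These generate the simple $\g$-modules under $\kk$, so $\Upsilon$ becomes $1$. By \eqref{eq:cyl}, $\sK$ becomes an element $t_K\in G$. It centralizes $\kk$ and acts on the Cartan subalgebra as $w_\bullet w_0=\theta$. Hence it induces the involution $\theta$ of $\g$.

Choose $t\in\bT$ conjugate to $t_K^{-1}$, and identify $K$ with the centralizer of $t$. This group is connected because $G$ is simply connected. In particular $W_K$ is the full stabilizer of $t$ in $W$.

\begin{lem}\label{lem:q1}
Over $\C[[\hbar]]$, the space $\Hom_{\Ui}(T,T')$ is spanned by the image of $\cH$, and it reduces to $\Hom_K(T,T')$ at $\hbar=0$.
\end{lem}

\begin{proof}
We may assume that the source is $\one$. At $\hbar=0$, the elements of $\cH(\one,T')$ are the $G$-equivariant polynomial maps $G\to T'$, and they act by evaluation at $t_K$. The conjugacy class of $t_K$ is closed, so every $K$-fixed vector is such a value. The reduction of $\Hom_{\Ui}(\one,T')$ embeds in the space of $K$-fixed vectors. Now apply Nakayama's lemma.
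\end{proof}

By lifting idempotents, $T$ is a direct sum of deformations $V^\imath(\mu)$ of the simple $K$-modules, with the classical multiplicities. They are absolutely simple over $\C((\hbar))$. By Lemmas~\ref{lem:trace}(1) and \ref{lem:q1}, the operator $\sK$ acts on $V^\imath(\mu)$ by a scalar $k(\mu)$, and $V^\imath(\mu)$ inherits a cylinder twist.

\subsection{Central characters}

The first-order computation in the next proof is the one which relates K-matrices to the cyclotomic Knizhnik--Zamolodchikov equation; see \cite{DNTY23}.

\begin{prop}\label{prop:central}
There is a convergent power series $\sigma(\hbar)$, with values orthogonal to the compact roots, such that $Z$ acts on $V^\imath(\mu)$ through the point $p_0q^{2\mu}$, where
\[
p_0=t\,q^{2(\rho_K+\sigma(\hbar))}.
\]
\end{prop}

\begin{proof}
(1) Write $k(\mu)=t^{-\mu}(1+\hbar a(\mu)+\cdots)$ and $\sK_D=t_K(1+\hbar k_1+\cdots)$. Let $\g=\kk\oplus\mathfrak p$. The braiding is the flip composed with $1+\hbar r+\cdots$, where $r=-\Omega+r_a$. Here $\Omega$ is the Casimir tensor, and $r_a$ is a combination of the $e_\alpha\wedge f_\alpha$. So
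\[
(\sK_T^{-1}\otimes1)\sK_{T\otimes D}=(1\otimes t_K)\big(1+\hbar B+\cdots\big),\qquad B=(1\otimes\theta)r_{21}+r+1\otimes k_1 .
\]
The terms of $r_a$ for roots spanned by $\mathbb I_\bullet$ lie in $\kk\otimes\kk$. The sum of the other terms is negated by $\theta\otimes\theta$. Hence $B=-2\Omega^{\kk}+1\otimes k_1$ modulo $\kk\otimes\mathfrak p$, where $\Omega^\kk$ is the Casimir tensor of $\kk$.

Take the trace of $B$ against a $K$-invariant projection onto a constituent $\mu'$ of the tensor product of constituents $\mu$ of $T$ and $\mu''$ of $D$. This projection commutes with $t_K\otimes1$ and $1\otimes t_K$. So $\kk\otimes\mathfrak p$ contributes nothing, and first-order perturbation theory gives
\[
a(\mu')-a(\mu)=-(C_{\mu'}-C_\mu-C_{\mu''})+a(\mu''),\qquad C_\mu=\|\mu+\rho_K\|^2-\|\rho_K\|^2 .
\]
Thus $a(\mu)+C_\mu$ is linear in $\mu$ and vanishes on the compact roots. In other words
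\[
a(\mu)=\|x_0\|^2-\|x_0+\mu\|^2,\qquad x_0=\rho_K+\sigma_0,
\]
for some $\sigma_0\in E_\C$ orthogonal to the compact roots.

(2) Let $Z$ act on $V^\imath(\mu_0)$ through a point $p$ with coordinates in Puiseux series. Its limit $p(0)$ is $W$-conjugate to $t$, by the description of the action at $\hbar=0$. Let $u\in E_\C$ be the coefficient of $2\hbar$ in $\log(p/p(0))$. We claim that $p$ can be chosen in its $W$-orbit so that $p(0)=t$ and $u=x$, where $x=x_0+\mu_0$.

Choose a Weyl chamber of $W$ whose closure contains the real part of $x$. It lies in the dominant chamber of $K$. Let $\mu$ vary in a closed cone with nonempty interior inside this open chamber, and let $D$ be the simple module with extremal weight $\mu$. Then $V^\imath(\mu_0+\mu)$ occurs in $V^\imath(\mu_0)\otimes D$. By Lemma~\ref{lem:trace}(2), its central character is $pq^{2\nu}$ for a weight $\nu$ of $D$ with $k(\mu_0+\mu)/k(\mu_0)=p^{-\nu}q^{-\|\nu\|^2}$. Therefore
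\begin{equation}\label{eq:norm}
p(0)^\nu=t^\mu,\qquad \|u+\nu\|^2-\|u\|^2=\|x+\mu\|^2-\|x\|^2 .
\end{equation}
Write $\nu=w(\mu-\gamma)$, where $\mu-\gamma$ is in the closed chamber and $\gamma$ is a sum of roots that are positive for it. Then $(\gamma,\mu)\le\|\mu\|^2-\|\nu\|^2$, which is $O(\|\mu\|)$ by \eqref{eq:norm}. So only finitely many pairs $(w,\gamma)$ occur.

For $\mu$ outside a proper algebraic subset, the pair which occurs makes the second equation in \eqref{eq:norm} an identity in $\mu$. Then $w^{-1}u=x+\gamma$ and $\|u\|^2=\|x\|^2$. So $2(x,\gamma)+\|\gamma\|^2=0$, and this forces $\gamma=0$. After replacing $p$ by $w^{-1}p$ we have $u=x$ and $\nu=\mu$.

If $x$ is regular, this choice of $p$ does not depend on $\mu$, and \eqref{eq:norm} gives $p(0)=t$. In general, $V^\imath(\mu_0+\mu)$ has central character $pq^{2\mu}$ and $x+\mu$ is regular. So again $p(0)=t$. This proves the claim.

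(3) Let $p_0$ be the point so obtained for $\mu_0=0$. It is unique, because $x_0$ is regular for $W_K$. So it is Galois invariant, and hence a power series. It is algebraic over the rational functions in a root of $q$, and hence convergent. Write $p_0=tq^{2(x_0+e(\hbar))}$ with $e(0)=0$. By Lemma~\ref{lem:trace}(2) and (2), the central character of $V^\imath(\mu)$ is $p_0q^{2\nu}$ for some $\nu$ with $x_0+\nu\in W_K(x_0+\mu)$. It remains to show that $e$ is $W_K$-invariant.

Let $\alpha$ be a simple root of $K$. Choose $\nu\in X$ such that $x_0+\nu$ is dominant for $K$ and lies on the wall of $\alpha$ only. Let $D$ have extremal weight $\nu$. Any other $\nu'$ with $x_0+\nu'\in W_K(x_0+\nu)$ is longer than $\nu$, so it is not a weight of $D$. Also no $V^\imath(\mu)$ has central character $p_0q^{2\nu}$, since $x_0+\nu$ is singular for $K$. So there is $f\in Z$ whose outer action on $\one\otimes D$ is zero, and which vanishes at all points $p_0q^{2\nu'}$ with $\nu'\neq\nu$ a weight of $D$, but not at $p_0q^{2\nu}$. Lemma~\ref{lem:trace}(3) gives $\delta(p_0q^{2\nu})=0$. Only the factor of $\alpha$ can vanish, so $(e,\alpha)=0$.
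\end{proof}

\subsection{Passage to the root of unity}\label{subsec:pass}

For large $\ell$, the point $\hbar_0$ lies in a disc on which $\sigma$ converges. The points $p_0q^{2\mu}$ are pairwise nonconjugate under $W$. So the isotypic decompositions above are defined over the field of meromorphic functions on this disc, and this field embeds in $F$. The Brauer group of $F$ is trivial. Hence the modules $V^\imath(\mu)$ are defined over $F$, Proposition~\ref{prop:central} holds there, and $\cH_F(T,T)$ surjects onto $\End_{\Ui}(T\otimes F)$.

Define $y$ by \eqref{eq:y} with $\sigma=\sigma(\hbar_0)$. The distance from $y$ to $o$ is bounded independently of $\ell$. For large $\ell$, the only hyperplanes near $o$ are those through $o$. They correspond to the compact roots and are integral. So $y$ lies on no hyperplane, and $W_K$ is a standard parabolic subgroup of $\cW$.

The substitution $\xi\mapsto-ho+\hbar(\sigma(\hbar)-\sigma(\hbar_0))$ is a local homomorphism $S\to R$ which takes $q^{2y}e^{2\xi}$ to $p_0$. By Proposition~\ref{prop:PRV} we obtain a functor
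\[
\Gamma:\cP\longrightarrow\Uidot_R\text{-modules},\qquad \Gamma(M_y\otimes T)=T,
\]
which commutes with tensoring by tilting modules.

\begin{prop}\label{prop:char}
If $M_x$ has multiplicity $m_x$ in $Y\in\cP$, then $[\Gamma Y\otimes F]=\sum_xm_x\sV(x)$.
\end{prop}

\begin{proof}
Let $Y$ be the image of an idempotent $e$ on $M_y\otimes T$. The functional $\operatorname{tr}$ of Lemma~\ref{lem:trace}(3) vanishes on commutators. Its value at $p_0$ factors through $\End_{\Ui}(T\otimes F)$, which is a product of matrix algebras. So on the factor indexed by $\mu$ it is a multiple $d_\mu$ of the matrix trace.

Let $n_\mu$ be the multiplicity of $V^\imath(\mu)$ in $\Gamma Y\otimes F$. Apply $\operatorname{tr}$ to $ef$, where $f\in Z$ acts by the outer action, and separate the central characters. This gives
\[
n_\mu d_\mu=\frac{\delta(p_0q^{2\mu})}{\delta(p_0)}\sum_{u\in W_K}(-1)^{|u|}m_{u(y+\mu)},
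\]
and the fraction is nonzero. For $e=1$, Weyl's character formula shows that $d_\mu$ equals this fraction whenever $\mu$ occurs in $T$. The result follows.
\end{proof}

\section{Intertwiners and $\imath$tilting modules}\label{sec:tilting}

In this section we show that $\Gamma$ is full, both over $R$ and at $q=\zeta$. We then classify the $\imath$tilting modules.

\subsection{Intertwiners}

For a module $N$ over $\U_R$ or $\U_\zeta$, put $N^\imath=\Hom_{\Uidot}(\one,N)$.

\begin{thm}\label{thm:full}
The following hold over $R$ and at $q=\zeta$.
\begin{enumerate}
\item The space $\Hom_{\Uidot}(T,T')$ is spanned by the image of $\cH(T,T')$. Its formation commutes with reduction modulo $h$.
\item The functor $N\mapsto N^\imath$ is exact on modules with a good filtration.
\end{enumerate}
\end{thm}

\begin{proof}
Call an element of $N^\imath$ \emph{annular} if it is obtained from an element of some $\cH(\one,T)$ by applying a $\U$-homomorphism $T\to N$. Let $N\to N'$ be a surjection whose kernel has a good filtration. Every map $T\to N'$ lifts to $N$, so annular elements lift to annular elements. It therefore suffices to show that all invariants are annular when $N$ has a good filtration. By induction on the filtration, we may take $N=H^0(\la)$.

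The highest weight vector generates a Weyl module under the integral form of $\Uidot$ \cite[proof of Theorem~5.3]{BW18}. By duality, an element of $H^0(\la)^\imath$ is determined by its lowest weight coefficient, and it is zero unless $\la\in\breve X$. So for $\la\in X^+\cap\breve X$ we must find an annular element whose lowest weight coefficient is a unit.

A tensor product of annular elements is annular. By the Cartan multiplication $H^0(\la)\otimes H^0(\la')\to H^0(\la+\la')$, it suffices to treat the finitely many generators $\la$ of the monoid $X^+\cap\breve X$. By the Cartan--Helgason theorem, the simple $G$-module of highest weight $\la$ has a $K$-fixed vector with nonzero lowest coefficient. By Lemma~\ref{lem:q1}, this vector is the value at $q=1$ of an annular element. That element involves finitely many Weyl modules, and we may choose it analytic near $\hbar=0$. For large $\ell$ these Weyl modules are tilting, and the coefficient is nonzero at $\hbar_0$.

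This proves (2) and, by adjunction, the first statement of (1). Homomorphisms over $R$ form a saturated submodule of $\Hom_R(T,T')$. So the second statement follows from the first.
\end{proof}

\subsection{The $\imath$tilting modules}

Let $\cT$ be the category of $\imath$tilting $\Uidot_\zeta$-modules. By Theorem~\ref{thm:full} and lifting of idempotents, its objects lift uniquely to summands of tilting $\U_R$-modules.

\begin{thm}\label{thm:tilting}
We have $\Gamma Y(x)=0$ unless $x=y+\mu$ with $\mu\in X_K^+$. The reductions $T^\imath_\zeta(\mu)$ of the modules $\Gamma Y(y+\mu)$ are the indecomposable objects of $\cT$, and they are pairwise nonisomorphic. Moreover
\begin{equation}\label{eq:tilt}
[\Gamma Y(y+\mu)\otimes F]=\sum_{g\in\cW/W_\la}P_{g,w_\mu}(1)\,\sV(g\la).
\end{equation}
\end{thm}

\begin{proof}
The functor $\Gamma$ is full, and a quotient of a local ring is local or zero. So each $\Gamma Y(x)$ is indecomposable or zero, and the same holds for its reduction. Every indecomposable object of $\cT$ arises in this way. Write $x=w\la$ with $w$ longest in $wW_\la$. Theorem~\ref{thm:P} and Proposition~\ref{prop:char} give the class of $\Gamma Y(x)\otimes F$.

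If $sw<w$ for a simple reflection $s\in W_K$, then $P_{sg,w}=P_{g,w}$ for all $g$, and this class is zero. Otherwise $w\in{}^K\cW$. Then no reflection $s\in W_K$ fixes $w\la$, since $sw$ would be a longer element of $wW_\la$. So $x=y+\mu$ with $\mu\in X_K^+$. Conversely, every $\mu\in X_K^+$ has $w_\mu\in{}^K\cW$. In \eqref{eq:tilt} the module $V^\imath(\mu)$ occurs once, and any other constituent $V^\imath(\mu')$ has $w_{\mu'}<w_\mu$. So these modules are nonzero and pairwise nonisomorphic.
\end{proof}

\section{Simple modules}\label{sec:simple}

In this section we identify $\cT$ with the tilting objects of an affine category $\cO$, and extend this identification to a quotient functor. The kernel is then described by cells.

\subsection{Affine parabolic category $\cO$}

The inward normal roots of the walls of $C$ define a generalized Cartan matrix whose components are affine. Let $\widehat\g$ be its Kac--Moody algebra, with Weyl group $\cW$. All its highest weights will be shifted by $\rho$. For $\la\in\overline C\cap(y+X)$, let $\widehat\la$ be the sum of the fundamental weights for the walls not containing $\la$.

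Let $\cO_\la$ be the category of finite length objects of the block of $-\widehat\la$ which are integrable for the Levi subalgebra of type $W_K$. Put $\cO=\bigoplus_\la\cO_\la$. This is a highest weight category indexed by $X_K^+$. If $y+\mu=g\la$, then the standard object $\Delta(\mu)$ and the simple object $L(\mu)$ have highest weight $-w_Kg\widehat\la$. We identify $[\Delta(\mu)]$ with $\sV(y+\mu)$. The theorem of Kashiwara and Tanisaki \cite[Theorem~1.1]{KT00} then reads
\begin{equation}\label{eq:KT}
[L(\mu)]=\sum_{g\in{}^K\cW}(-1)^{|x_\mu|-|g|}P_{w_Kg,\,w_Kx_\mu}(1)\,\sV(g\la).
\end{equation}

The translation functors on $\cP$ descend to $\cT$, because $\Gamma$ is full and commutes with tensor products. So does \eqref{eq:elem}.

\begin{prop}\label{prop:O}
The category $\cT$ is equivalent to the category of tilting objects of $\cO$. The module $T_\zeta^\imath(\mu)$ corresponds to the indecomposable tilting object with label $\mu$, whose class is \eqref{eq:tilt}. Under the induced equivalence $K^b(\cT)\simeq D^b(\cO)$, the translation functors and the functors $-\otimes T$ preserve $\cO$.
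\end{prop}

\begin{proof}
Let $\cO^+_\la$ be the block of $\widehat\la$, of positive level, in the full category $\cO$ of $\widehat\g$. Fiebig \cite{Fi06} proved that its deformed projective objects embed fully faithfully into bimodules, in such a way that translation onto and out of the walls become restriction and induction. Morphisms between projectives are obtained by killing the maximal ideal of the deformation ring. The bimodules are those of \S\ref{subsec:indec}, formed with the Kac--Moody realization. As in the proof of Theorem~\ref{thm:P}, the category obtained by killing the maximal ideal does not depend on the realization; for singular $\la$ this follows by adjunction. So $\cP_\la/\mathfrak m$ is the category of projectives in $\cO_\la^+$, compatibly with translation.

The projectives of the parabolic subcategory $\cO^{+,K}_\la$ are obtained by killing the $Y(x)$ with $x\notin y+X_K^+$. By Theorems~\ref{thm:full} and \ref{thm:tilting}, $\Gamma$ induces a full and essentially surjective functor from the projectives of $\bigoplus_\la\cO^{+,K}_\la$ to $\cT$. By BGG reciprocity, the multiplicities of parabolic Verma modules in these projectives are the coefficients in \eqref{eq:tilt}. So corresponding morphism spaces have the same dimension, and the functor is an equivalence.

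The translation functors are biadjoint, so they extend to exact functors on the $\cO_\la^+$. These preserve the parabolic subcategories and commute with the passage to the largest parabolic quotient. They also preserve Verma flags. Hence the translate of a parabolic Verma module is filtered by quotients of parabolic Verma modules. A comparison of characters, using the resolution by Verma modules, shows that these quotients are not proper. So parabolic Verma flags are preserved.

Compose the Arkhipov--Soergel equivalence \cite[Theorem~2.1, \S7]{So98} with the duality of $\cO$. This gives an exact equivalence from the objects of $\cO^{+,K}_\la$ with a finite parabolic Verma flag to the objects of $\cO_\la$ with a costandard flag. It takes projective objects to tilting objects. So the translation functors on $D^b(\cO)$ preserve costandard flags, and are left $t$-exact. Their adjoints are again translation functors, so they are $t$-exact. By \eqref{eq:elem}, so are the functors $-\otimes T$.
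\end{proof}

From now on we work at $q=\zeta$. Note that $\one=T^\imath_\zeta(0)$ is the simple object $L(0)$ of $\cO$.

\begin{lem}\label{lem:heart}
Let $T^\bullet$ be a bounded complex of tilting $\U_\zeta$-modules with cohomology in degree $0$ only. If $N\in\cO$, then $N\otimes T^\bullet\in\cO$.
\end{lem}

\begin{proof}
The Grothendieck group of $\cO$ is the representation ring of $K$, which is a domain. On it, $-\otimes\mathrm{St}$ is multiplication by a nonzero character. So this $t$-exact functor kills no nonzero object of $\cO$. The complex $T^\bullet\otimes\mathrm{St}$ consists of projective-injective modules and has projective cohomology. So it is homotopy equivalent to a tilting module. Hence $N\otimes T^\bullet\otimes\mathrm{St}\in\cO$, and the lemma follows.
\end{proof}

\subsection{The forgetful functor}

Let $\For$ be the forgetful functor from $\cT$ to vector spaces. It extends to $K^b(\cT)=D^b(\cO)$.

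\begin{lem}\label{lem:rep}
Given finitely many objects $N\in\cT$, there is a $\U_\zeta$-module $V=\bigoplus_\gamma V_\gamma$ with a Weyl filtration, where $\gamma$ runs over a finite subset of $X_\imath$, with the following properties. Each $V_\gamma$ is generated under $\Uidot_\zeta$ by a vector $v_\gamma$ of weight $\gamma$. For each of the given $N$, evaluation at $\sum v_\gamma$ is a bijection $\Hom_{\Uidot_\zeta}(V,N)\to N$.
\end{lem}

\begin{proof}
We may assume that there is one $N$, and that it is the restriction of a tilting module $T$. Recall from \cite{BW18} the module
\[
L^\imath(\la,\mu)=\U\,v\subset V(\la)\otimes V(\mu),\qquad v=\eta_{w_\bullet\la}\otimes\eta_\mu .
\]
It is a based module \cite[Corollary~2.7]{BW18}, so its integral form has a Weyl filtration \cite[27.1]{Lu94}. This form is generated by $v$ under the integral form of $\Uidot$ \cite[proof of Corollary~6.19]{BW18}. The weight of $v$ in $X_\imath$ is the class of $\mu-\tau\la$. It suffices to find, for each $\gamma$, a pair $(\la,\mu)$ of class $\gamma$ such that, for generic $q$, the annihilator of $v$ in $\Ui$ kills all vectors of weight $\gamma$ in $T$. Indeed, each such vector is then the image of $v$ under a homomorphism over $R$.

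Let $n\in T$ have weight $\nu\in X$. For $\la,\mu\gg0$ with $\mu-\tau\la=\nu$, there is a $\U$-homomorphism ${}^\omega V(\tau\la)\otimes V(\mu)\to T$ which takes the tensor product of the lowest and the highest weight vector to $n$ \cite[23.3.10]{Lu94}. Compose it with the $\Ui$-isomorphism $V(\la)\to{}^\omega V(\tau\la)$ of \cite[Theorem~4.18]{BW18}. This gives a $\Ui$-homomorphism with $v\mapsto n$.

It remains to see that any two pairs of class $\gamma$ are dominated by a third. There are $\Ui$-homomorphisms, respecting the generators,
\[
L^\imath(\la+\tau\nu,\mu+\nu)\to L^\imath(\la,\mu),\qquad L^\imath(\la,\mu+\nu')\to L^\imath(\la,\mu),
\]
for $\nu\in X^+$ and $\nu'\in X^+\cap\breve X$. The first is \cite[Proposition~6.12]{BW18}. For the second, embed $V(\mu+\nu')$ in $V(\nu')\otimes V(\mu)$ and move $V(\nu')$ to the left by the braiding. Since $\nu'$ is fixed by $w_\bullet$, the braiding only rescales the generator. Then apply a nonzero $\Ui$-homomorphism $V(\nu')\to\one$. Using the first maps we can make the weights $\la$ of two given pairs equal. Using the second we can then make the weights $\mu$ equal, because $\breve X$ is generated by its dominant elements.
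\end{proof}

Choose a finite tilting coresolution $V\to T^\bullet$. By Theorem~\ref{thm:full}(2), the complex $\Hom_{\Uidot_\zeta}(T^\bullet,N)$ is a resolution of $\Hom_{\Uidot_\zeta}(V,N)=\For(N)$. This is natural in the given objects $N$.

\begin{prop}\label{prop:exact}
The functor $\For$ is exact on $\cO$. For a simple object $L\in\cO$, we have $\For(L)\ne0$ if and only if $L(0)$ is a composition factor of $L\otimes T$ for some tilting module $T$.
\end{prop}

\begin{proof}
Represent $N\in\cO$ by a bounded complex in $\cT$. Choose $V$ for its terms and for their duals with respect to $\wp$; these duals again lie in $\cT$. Let $(T^\bullet)^*$ be the dual of $T^\bullet$, and let $(T^\bullet)^\wp$ be its dual with respect to $\wp$. Then
\[
\For(N)\cong R\Hom_\cO\big(\one,N\otimes(T^\bullet)^*\big),\qquad \For(N)^*\cong R\Hom_\cO\big(N,\one\otimes(T^\bullet)^\wp\big).
\]
By Lemma~\ref{lem:heart}, all the arguments on the right lie in $\cO$. So both complexes have cohomology in nonnegative degrees. Hence $\For(N)$ is concentrated in degree $0$, and
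\[
\For(N)=\Hom_\cO\big(L(0),N\otimes(T^\bullet)^*\big).
\]
The object $N\otimes(T^\bullet)^*$ is a subquotient of $N\otimes(T^0)^*$. This proves one implication. Conversely, if $\For(L)=0$ then $\For(L\otimes T)=\For(L)\otimes T=0$. Since $\For(L(0))\ne0$, the object $L(0)$ is not a composition factor of $L\otimes T$.
\end{proof}

The space $\For(N)$ is the cohomology of a complex of $\imath$tilting modules. So $\For$ lifts to an exact functor $\cO\to\cC$.

\begin{thm}\label{thm:quotient}
The functor $\For$ induces an equivalence $\cO/\ker(\For)\simeq\cC$. It restricts to an equivalence between the tilting objects of $\cO$ and $\cT$.
\end{thm}

\begin{proof}
By Takeuchi's reconstruction theorem \cite{Ta77}, the category $\cO/\ker(\For)$ is the category of finite-dimensional comodules over a coalgebra whose dual is the algebra of natural endomorphisms of the vector space valued functor $\For$. Let $\phi$ be such an endomorphism. We claim that on any object it agrees with an element of $\Uidot_\zeta$.

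Every object of $\cO$ is a subquotient of a tilting object. So we may take $N\in\cT$. Choose $V$ and $T^\bullet$ for $N$, and put $v=\sum v_\gamma$. The endomorphism $\phi$ preserves $V=\ker(T^0\to T^1)$. The vector $v$ generates $V$, so $\phi(v)=uv$ for some $u\in\Uidot_\zeta$. Every $n\in N$ equals $f(v)$ for a $\Uidot_\zeta$-homomorphism $f:V\to N$, and $f$ extends to $T^0$. Hence $\phi(n)=f(\phi(v))=un$. This proves the claim.

It follows that the functor from $\cO/\ker(\For)$ to $\Uidot_\zeta$-modules is fully faithful, and that its image is closed under subquotients. The image contains $\cT$. Every finite-dimensional $\U_\zeta$-module embeds in a tilting module, by tensoring with $\mathrm{St}\otimes\mathrm{St}^*$. So the image is $\cC$. The last statement is Proposition~\ref{prop:O}.
\end{proof}

\subsection{Cells}

In the Grothendieck group of $\cC$, we write $\sV(y+\mu)$ for the class of the reduction of any lattice in $V^\imath(\mu)$. By \eqref{eq:tilt} and unitriangularity, this is the class of $\For\Delta(\mu)$.

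\begin{thm}\label{thm:simple}
We have $\For L(\mu)\ne0$ if and only if $w_Kx_\mu$ lies in the right cell of $w_K$. For these $\mu$, the modules $L^\imath_\zeta(\mu)=\For L(\mu)$ are the simple objects of $\cC$, each occurring once. For every $\mu$, the class of $\For L(\mu)$ is given by \eqref{eq:KT}.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:quotient} only the first statement needs proof. First let $\la=y$. Embed the Grothendieck group of $\cO_y$ in $\Z[\cW]$ by sending the Verma module of highest weight $-g\widehat y$ to $g$. Then $\Theta_s$ acts as right multiplication by $1+s$. By \eqref{eq:KT}, the class of $L(\mu)$ is the specialization of the Kazhdan--Lusztig basis element $C_{w_Kx_\mu}$ of \cite{KL79}. The structure constants of $\Theta_s$ in this basis are nonnegative, and they define the right preorder $\le_R$. So $L(\mu')$ is a composition factor of the image of $L(\mu)$ under some Bott--Samelson functor if and only if $w_Kx_{\mu'}\le_Rw_Kx_\mu$.

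Each Bott--Samelson functor is a summand of a functor $-\otimes T$. By Proposition~\ref{prop:exact} and \eqref{eq:elem}, we conclude that $\For L(\mu)\ne0$ if and only if $w_K\le_Rw_Kx_\mu$. The reverse relation $w_Kx_\mu\le_Rw_K$ always holds, because the lengths add. This proves the statement for $\la=y$.

In general, define $\mu'\in X_K^+$ by $y+\mu'=x_\mu y$, so that $x_{\mu'}=x_\mu$. By \eqref{eq:KT} we have $\sT_y^\la L(\mu')=L(\mu)$. By adjunction, $L(\mu')$ is a composition factor of $\sT_\la^yL(\mu)$. The kernel of $\For$ is stable under translation functors. So it contains $L(\mu)$ if and only if it contains $L(\mu')$.
\end{proof}

\begin{rem}\label{rem:cell}
The value of Lusztig's $a$-function \cite{Lu87} on $w_K$ is the number of positive compact roots. Its largest value on $\cW$ is the number of positive integral roots, that is, of positive roots orthogonal to an integral hyperplane. If no noncompact root is integral, these numbers agree. Then all the elements $w_Kx_\mu$ lie in one right cell, and \eqref{eq:KT} is Lusztig's formula for $K$.

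If some noncompact root is integral, the lowest two-sided cell does not contain $w_K$. It does contain elements $w_Kx$ with $x\in{}^K\cW$. So $\cC$ is then a proper quotient of $\cO$.
\end{rem}

\begin{example}
Let $\kk$ be semisimple. A noncompact root $\alpha$ is integral if and only if $-\zeta^{2(\rho_K,\alpha)}$ is a power of $\zeta^{(\alpha,\alpha)}$. This requires $\ell$ to be even. Suppose also that $\g$ is simple and simply laced. The parity of $2(\rho_K,\alpha)$ is the same for all noncompact $\alpha$. Suppose that it is even and $4\mid\ell$, or that it is odd and $\ell\equiv2\pmod4$. Then $\cW$ is the affine Weyl group of $\g$, and the Dynkin diagram of $W_K$ is obtained from the affine diagram by deleting a node with label $2$.
\end{example}

\begin{example}
Consider type AI$_1$ with $\kappa=0$, and let $4\mid\ell$. Here $X=\Z$ and $W_K$ is trivial. The K-matrix is antidiagonal on the two-dimensional module, so $\sigma=0$. In the coordinate $\mu$, the group $\cW$ is generated by the reflections in $\pm\ell/4$. The right cell of $1$ is $\{1\}$. So the simple modules are the one-dimensional modules indexed by $|\mu|\le\ell/4$, in agreement with the identity $[n]=[\ell/2-n]$. All the polynomials $P_{g,w}$ equal $1$. Hence the dimension of $T^\imath_\zeta(\mu)$ is the number of cosets $gW_\la$ with $g\le w_\mu$.
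\end{example}

\begin{thebibliography}{DNTY23}

\bibitem[Ab21]{Ab21} N.~Abe, \emph{A bimodule description of the Hecke category}, Compos. Math. \textbf{157} (2021); arXiv:1901.02336.

\bibitem[An03]{An03} H.~H.~Andersen, \emph{The strong linkage principle for quantum groups at roots of $1$}, J. Algebra \textbf{260} (2003).

\bibitem[BK19]{BK19} M.~Balagovi\'c and S.~Kolb, \emph{Universal K-matrix for quantum symmetric pairs}, J. Reine Angew. Math. \textbf{747} (2019), 299--353.

\bibitem[BS21]{BS21} H.~Bao and T.~Sale, \emph{Quantum symmetric pairs at roots of $1$}, Adv. Math. \textbf{380} (2021).

\bibitem[BSo]{BSo} H.~Bao and J.~Song, \emph{Symmetric subgroup schemes, Frobenius splittings, and quantum symmetric pairs}, arXiv:2212.13426.

\bibitem[BW18]{BW18} H.~Bao and W.~Wang, \emph{Canonical bases arising from quantum symmetric pairs}, Invent. Math. \textbf{213} (2018), 1099--1177.

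\bibitem[BBJ18]{BBJ18} D.~Ben-Zvi, A.~Brochier and D.~Jordan, \emph{Quantum character varieties and braided module categories}, Selecta Math. \textbf{24} (2018).

\bibitem[BG80]{BG80} J.~Bernstein and S.~Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compos. Math. \textbf{41} (1980).

\bibitem[DNTY23]{DNTY23} K.~De Commer, S.~Neshveyev, L.~Tuset and M.~Yamashita, \emph{Comparison of quantizations of symmetric spaces: cyclotomic Knizhnik--Zamolodchikov equations and Letzter--Kolb coideals}, Forum Math. Pi \textbf{11} (2023).

\bibitem[EW14]{EW14} B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. \textbf{180} (2014).

\bibitem[EW16]{EW16} B.~Elias and G.~Williamson, \emph{Soergel calculus}, Represent. Theory \textbf{20} (2016).

\bibitem[ES98]{ES98} P.~Etingof and K.~Styrkas, \emph{Algebraic integrability of Macdonald operators and representations of quantum groups}, Compos. Math. \textbf{114} (1998).

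\bibitem[EV02]{EV02} P.~Etingof and A.~Varchenko, \emph{Dynamical Weyl groups and applications}, Adv. Math. \textbf{167} (2002).

\bibitem[Fi06]{Fi06} P.~Fiebig, \emph{The combinatorics of category $\cO$ over symmetrizable Kac--Moody algebras}, Transform. Groups \textbf{11} (2006).

\bibitem[Ir85]{Ir85} R.~Irving, \emph{Projective modules in the category $\cO_S$: self-duality}, Trans. Amer. Math. Soc. \textbf{291} (1985).

\bibitem[Jo95]{Jo95} A.~Joseph, \emph{Quantum groups and their primitive ideals}, Springer, 1995.

\bibitem[Kan98]{Kan98} M.~Kaneda, \emph{Based modules and good filtrations in algebraic groups}, Hiroshima Math. J. \textbf{28} (1998).

\bibitem[Ka93]{Ka93} M.~Kashiwara, \emph{Global crystal bases of quantum groups}, Duke Math. J. \textbf{69} (1993).

\bibitem[KT00]{KT00} M.~Kashiwara and T.~Tanisaki, \emph{Characters of irreducible modules with non-critical highest weights over affine Lie algebras}, in: Representations and quantizations (Shanghai, 1998), China High. Educ. Press, 2000.

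\bibitem[KL79]{KL79} D.~Kazhdan and G.~Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. \textbf{53} (1979).

\bibitem[KL93]{KL93} D.~Kazhdan and G.~Lusztig, \emph{Tensor structures arising from affine Lie algebras I--IV}, J. Amer. Math. Soc. \textbf{6} (1993) and \textbf{7} (1994).

\bibitem[Ko14]{Ko14} S.~Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. \textbf{267} (2014).

\bibitem[LNX22]{LNX22} C.-J.~Lai, D.~Nakano and Z.~Xiang, \emph{On $q$-Schur algebras corresponding to Hecke algebras of type B}, Transform. Groups \textbf{27} (2022).

\bibitem[Le99]{Le99} G.~Letzter, \emph{Symmetric pairs for quantized enveloping algebras}, J. Algebra \textbf{220} (1999).

\bibitem[Lo23]{Lo23} I.~Losev, \emph{Quantum category $\cO$ vs affine Hecke category}, arXiv:2310.03153.

\bibitem[Lu87]{Lu87} G.~Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra \textbf{109} (1987).

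\bibitem[Lu94]{Lu94} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1994.

\bibitem[MW23]{MW23} D.~Munasinghe and B.~Webster, \emph{On the representation theory of Schur algebras in type B}, arXiv:2307.10406.

\bibitem[RSVV16]{RSVV16} R.~Rouquier, P.~Shan, M.~Varagnolo and E.~Vasserot, \emph{Categorifications and cyclotomic rational double affine Hecke algebras}, Invent. Math. \textbf{204} (2016).

\bibitem[Se00]{Se00} A.~Sevostyanov, \emph{Quantum deformation of Whittaker modules and the Toda lattice}, Duke Math. J. \textbf{105} (2000).

\bibitem[So90]{So90} W.~Soergel, \emph{Kategorie $\cO$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[So98]{So98} W.~Soergel, \emph{Character formulas for tilting modules over Kac--Moody algebras}, Represent. Theory \textbf{2} (1998).

\bibitem[SZ26]{SZ26} J.~Song and W.~Zhang, \emph{Representations of quantum symmetric pairs at roots of unity}, arXiv:2601.19670.

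\bibitem[St03]{St03} C.~Stroppel, \emph{Category $\cO$: quivers and endomorphism rings of projectives}, Represent. Theory \textbf{7} (2003).

\bibitem[Ta77]{Ta77} M.~Takeuchi, \emph{Morita theorems for categories of comodules}, J. Fac. Sci. Univ. Tokyo \textbf{24} (1977).

\bibitem[Vu26]{Vu26} T.~Vu, \emph{Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category}, arXiv:2606.26331.

\end{thebibliography}

\end{document}
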